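\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\CC{\mathcal C}
\def\LL{\mathcal L}
\def\OO{\mathcal O}
\def\XX{\mathcal X}
\def\YY{\mathcal Y}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}

\title[The torsion order of a quartic threefold]{Lines, conics and the torsion order\\ of a quartic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that twelve times the diagonal of a smooth complex quartic threefold
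decomposes in the Chow group, and that for a very general quartic no smaller multiple does.
The upper bound comes from the conics meeting a line. The lower bound comes from
degenerations carrying Brauer classes of orders three and four.

In particular, a unirational parametrization of a very general quartic threefold,
if there is one, has degree divisible by twelve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X \subset \P^{n+1}$ be a smooth complex hypersurface of degree $d \le n+1$.
All points of $X$ are rationally equivalent, so by \cite{BS} some positive multiple
of the diagonal can be written as
\[
N \cdot \Delta_X = N\cdot [X \times x] + Z \quad \text{in } \CH_n(X \times X),
\]
where $x \in X$ and the support of $Z$ does not dominate the first factor.
The least such $N$ is the torsion order $\Tor(X)$ \cite{CL, Ka}.
It is a stable birational invariant which divides the degree of every unirational
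parametrization; its basic properties are recalled in Section \ref{sec-tor}.

\medskip

The problem of computing $\Tor(X)$ for a very general $X$ has been studied since the work
of Chatzistamatiou and Levine \cite{CL}. In dimension three the following is known.
\begin{itemize}
\item $d \le 2$: $X$ is rational, and $\Tor(X) = 1$.

\item $d = 3$: $X$ has a unirational parametrization of degree two. Engel,
de Gaay Fortman and Schreieder \cite{EGS} proved that $\Tor(X) \ne 1$,
so that $\Tor(X) = 2$.

\item $d = 4$: $X$ is irrational by Iskovskikh and Manin \cite{IM}.
Colliot-Th\'el\`ene and Pirutka \cite{CTP} proved that $\Tor(X)$ is even,
and it divides $24$ by the method of Roitman \cite{Ro, CL}.
\end{itemize}

\medskip

We settle the last case. Our main result (Theorem \ref{thm-main}) says that
$\Tor(X)$ divides $12$ for every smooth quartic threefold, and that
\[
\Tor(X) = 12
\]
for a very general one. As far as we know, the torsion order of a very general
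Fano hypersurface of degree $d \ge 4$ had not been computed in any dimension.

\medskip

Let us compare this with the general bounds. Roitman's argument shows that $\Tor(X)$ divides $d!$.
Lower bounds are obtained by the degeneration method of Voisin \cite{V2}
and Colliot-Th\'el\`ene--Pirutka \cite{CTP}.
Extending a theorem of Totaro \cite{To}, Chatzistamatiou and Levine \cite{CL} showed that for a very general $X$
a prime power $p^m$ divides $\Tor(X)$ if $d \ge p^m \lceil \frac{n+2}{p^m+1} \rceil$,
and $p$ is odd or $n$ is even.
Schreieder \cite{Sch2} obtained divisibility by every integer up to $d - \log_2 n$;
see \cite{LZ} for complete intersections.
Recently Hotchkiss \cite{Ho} for $d \ge 5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}
for $d = 4$, showed that $\Tor(X) \ne 1$ in every dimension.

For quartic threefolds none of these results gives more than a factor of two.
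Divisibility by $12$ was known for the generic quartic over the field
generated by its coefficients \cite{CL}. That bound says nothing about complex quartics,
since the torsion order can drop in a field extension: for cubic threefolds it drops from $6$ to $2$.

\medskip

Our upper bound follows from two relations in $\CH_3(X \times X)$:
\[
24 \cdot \Delta_X + \Phi \equiv 0, \qquad 348 \cdot \Delta_X + \Psi_\ell \equiv 0.
\]
Here $\Phi$ consists of pairs of points on a line in $X$, and $\Psi_\ell$ of pairs of points on a conic
in $X$ which meets a fixed line $\ell \subset X$. The congruences hold modulo cycles which
come from $\P^4 \times \P^4$, $\ell \times X$ or $X \times \ell$
(Theorems \ref{thm-lines} and \ref{thm-conics}).
The first relation goes back to Bloch and Murre \cite{BM} and Roitman \cite{Ro}.
For the second we use Voisin's method of spreading out cycles \cite{V1} (see also \cite{FLV})
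with integer coefficients, and we find the number $348$ in the quantum cohomology of $X$.
Note that $\gcd(24, 348) = 12$.

\medskip

For the lower bound we use the invariant of Artin and Mumford \cite{AM}, the torsion in
the third cohomology group.
We blow up five points and two lines in $\P^3$, contract several rational curves to nodes,
and smooth the nodes. The anticanonical model of the resulting manifold is a limit of quartics.
Its torsion measures the failure of the contracted curves to span a primitive sublattice
of the second homology. Six suitable curves produce an element of order three, and seven
produce an element of order four.

This surgery is due to Clemens \cite{Cl} and Friedman \cite{Fr}. Torsion on
non-K\"ahler small resolutions has been used in a similar spirit for Calabi--Yau threefolds \cite{KKSS}.
To pass from the degeneration to a very general quartic we follow Schreieder \cite{Sch1, Sch2}.

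\medskip

Section \ref{sec-tor} contains standard material on the torsion order.
In Section \ref{sec-curves} we introduce the correspondences $\Phi$ and $\Psi_\ell$,
and in Section \ref{sec-relations} we prove the two relations.
The degenerations are constructed in Section \ref{sec-degen}, which is independent
of the two preceding sections.
Section \ref{sec-main} puts the bounds together and gives applications.

\section{The torsion order of a variety}
\label{sec-tor}

All varieties are complex, and Chow groups have integer coefficients.

\subsection{Generalities}

\begin{definition}
Let $Y$ be an integral projective variety of dimension $n$, and let $N$ be an integer.
We say that $N\Delta_Y$ \emph{decomposes} if
\[
N \cdot \Delta_Y = [Y \times z] + Z \quad \text{in } \CH_n(Y \times Y),
\]
where $z$ is a zero-cycle, and $Z$ is supported on $D \times Y$ for a proper closed subset $D \subset Y$.
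The least positive $N$ with this property, if there is one, is the \emph{torsion order} $\Tor(Y)$.
\end{definition}

The integers $N$ for which $N\Delta_Y$ decomposes form a subgroup of $\Z$, so they are the multiples of $\Tor(Y)$.
For smooth projective varieties the torsion order is a stable birational invariant \cite{CL, Ka}.

Let $K = \C(Y)$, and let $\eta \in Y(K)$ be the generic point. By the localization sequence,
$N\Delta_Y$ decomposes if and only if
\begin{equation}\label{eq-generic}
N \cdot \eta = z_K \quad \text{in } \CH_0(Y_K)
\end{equation}
for some zero-cycle $z$ on $Y$.

If $g: W \to Y$ is a generically finite morphism of degree $e \ge 1$, then
$(g \times g)_* \Delta_W = e \cdot \Delta_Y$. Therefore
\begin{equation}\label{eq-degree}
\Tor(Y) \mid e \cdot \Tor(W).
\end{equation}

\begin{example}\label{ex-conic}
Let $W$ be smooth and projective, and let $g: W \to \P^m$ be a morphism whose generic fiber is a smooth conic.
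Then $\Tor(W)$ divides $2$. Indeed, put $K = \C(W)$ and consider the homomorphism
\[
\CH_0(\P^m_K) \to \CH_0(W_K), \quad z \mapsto c_1(W) \cdot g^*z.
\]
The fiber over $g(\eta)$ is a conic with the rational point $\eta$, so $g(\eta)$ is sent to $2\eta$.
Since $g(\eta)$ is rationally equivalent to a complex point, (\ref{eq-generic}) holds with $N = 2$.
\end{example}

\subsection{Specialization}

\begin{lemma}[\cite{V2, CTP, CL}]\label{lemma-spec}
Let $\YY \to T$ be a flat projective family with integral fibers over a smooth connected curve.
If $N\Delta$ decomposes on uncountably many fibers, then it decomposes on every fiber.
\end{lemma}
\begin{proof}
The family is defined over a countable algebraically closed field. The fiber over any point
not defined over this field is isomorphic to the geometric generic fiber, via an
isomorphism of fields $\C \simeq \overline{\C(T)}$.
So after a finite base change $N\Delta$ decomposes on the generic fiber.
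Now apply the specialization homomorphism of Chow groups \cite[20.3]{Fu}.
It takes the diagonal to the diagonal, and it preserves the form of a decomposition, because
the limit of $D$ has the same dimension as $D$.
\end{proof}

\subsection{The torsion order and the Artin--Mumford invariant}

We need the following special case of Schreieder's criterion \cite{Sch1, Sch2}.

\begin{proposition}\label{prop-brauer}
Let $Y$ be a normal projective threefold, and let $\tau: Y' \to Y$ be a projective resolution
all of whose exceptional divisors are birationally ruled. If $N\Delta_Y$ decomposes, then $N$
annihilates the torsion subgroup of $H^3(Y', \Z)$.
\end{proposition}
\begin{proof}
Put $K = \C(Y)$. The Brauer group $\Br(Y')$ surjects onto the torsion subgroup of $H^3(Y', \Z)$
and injects into $\Br(K)$. Evaluation at closed points followed by corestriction defines a pairing
\[
\Br(Y') \times \CH_0(Y'_K) \to \Br(K);
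\]
see \cite[Chapters 3, 4, 6]{CTS} for these facts.
Let $\alpha \in \Br(Y')$. Its image in $\Br(K)$ is $\langle \alpha, \eta \rangle$,
so we have to show that $\langle \alpha, N\eta \rangle = 0$.

Let $E \subset Y'$ be the exceptional locus of $\tau$. Restrict (\ref{eq-generic}) to the open set
$Y - \tau(E) \simeq Y' - E$. The localization sequence gives
\[
N \cdot \eta = z'_K + w \quad \text{in } \CH_0(Y'_K),
\]
where $z'$ is a zero-cycle on $Y'$, and $w$ is supported on $E_K$.
We have $\langle \alpha, z'_K \rangle = 0$, because $\Br(\C) = 0$.

The value of $\alpha$ at a closed point of $E_K$ is pulled back from its value at a scheme point $\xi \in E$.
If the closure of $\xi$ is a point or a curve, this value is zero by Tsen's theorem.
Otherwise the closure of $\xi$ is an exceptional divisor, and $\alpha(\xi)$ comes from the Brauer group
of a resolution of this divisor. The Brauer group of a smooth projective ruled surface is zero.
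Thus $\langle \alpha, w \rangle = 0$.
\end{proof}

\section{The varieties of lines and conics on a quartic}
\label{sec-curves}

\subsection{Definitions}

Let $X \subset \P^4$ be a quartic threefold with hyperplane class $H$.
We write $F$ for the Hilbert scheme of lines on $X$, and $S$ for the Hilbert scheme of conics.
The universal curves are $\LL \subset F \times X$ and $\CC \subset S \times X$.

\begin{lemma}\label{lemma-general}
For $X$ in a dense open set of smooth quartics, $F$ is a smooth curve, $S$ is a smooth surface, and
every conic on $X$ is reduced.
\end{lemma}
\begin{proof}
Lines in $\P^4$ form a smooth variety of dimension $6$, and conics form a smooth variety
of dimension $11$, in which the double lines have dimension $8$.
The restrictions of quartic forms to these curves define vector bundles of ranks $5$ and $9$,
which are globally generated by $H^0(\P^4, \OO(4))$.
The schemes $F$ and $S$ are the zero loci of the sections given by the equation of $X$,
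so the claims follow from Bertini's theorem.
\end{proof}

We call a quartic with these properties \emph{general}. Two enumerative facts will be used
\cite{CMW, CJ}:
\begin{itemize}
\item the lines on a general quartic sweep out a surface of degree $320$;
\item there are $972$ conics through a general point.
\end{itemize}

Let $X$ be general, and let $\ell \subset X$ be a line. The conics meeting $\ell$ define the class
\[
D_\ell = pr_{S*}\bigl([\CC] \cdot [S \times \ell]\bigr) \in \CH_1(S).
\]

\begin{definition}\label{def-corr}
The correspondence $\Phi \in \CH_3(X \times X)$ is the push-forward of $[\LL \times_F \LL]$.
The correspondence $\Psi_\ell \in \CH_3(X \times X)$ is the push-forward of the flat pull-back of $D_\ell$
to $\CC \times_S \CC$.
\end{definition}

A one-parameter family of curves sweeps out a surface. Hence both classes are represented by
cycles whose supports do not dominate the first factor.

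\subsection{The action on the middle cohomology}

\begin{proposition}\label{prop-quantum}
Let $X$ be a general quartic, and let $\ell \subset X$ be a line. The operators induced by $\Phi$ and $\Psi_\ell$ on
$H^3(X, \Q)$ satisfy
\[
\Phi^2 = 4\, \Psi_\ell + 80\, \Phi + 3888 \cdot \mathrm{Id}.
\]
\end{proposition}
\begin{proof}
We use the associativity of the small quantum product on $H^*(X, \Q)[q]$ \cite{KM, Be}.
Since $c_1(X) = H$, the variable $q$ has cohomological degree two.

Let $M_e$ be the moduli stack of unpointed stable maps to $X$ of genus zero and degree $e$.
For $a \in H^k(X, \Q)$, let $\hat a \in H^{k-2}(M_e, \Q)$ be obtained by pulling $a$ back
to the universal curve and integrating along the fibers. Then $\hat H = e$, and the three-point
Gromov--Witten invariants are
\[
\langle a, b, c \rangle_e = \int_{[M_e]^{vir}} \hat a \, \hat b \, \hat c.
\]

We have $M_1 = F$, which is smooth of the expected dimension.
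In $M_2$ the closed embeddings form an open substack. All conics on $X$ are reduced, so this substack
is isomorphic to $S$. In particular it is also closed, and it is smooth of the expected dimension two.
Its complement consists of double covers of lines, and maps to $F$.
On the complement, $\hat a$ is twice the pull-back of the corresponding class on the curve $F$.
So a product $\hat a \hat b \hat c$ of degree four vanishes there.
It follows that the invariants of degrees one and two are ordinary integrals over $F$ and $S$.

In $H^4(X, \Q)$ we have $H^2 = 4[\ell]$. The two enumerative facts give
\[
\langle H, H, [\ell] \rangle_1 = 320/4 = 80, \qquad \langle H, H, [pt] \rangle_2 = 2 \cdot 2 \cdot 972 = 3888,
\]
that is
\begin{equation}\label{eq-HH}
H * H = 4[\ell] + 80\, qH + 3888\, q^2.
\end{equation}

Let $\alpha, \beta \in H^3(X, \Q)$. The class on $S$ associated to $[\ell]$ is $D_\ell$. By
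Definition \ref{def-corr},
\[
\langle H, \alpha, \beta \rangle_1 = \int_X \Phi(\alpha) \, \beta, \qquad
\langle [\ell], \alpha, \beta \rangle_2 = \int_X \Psi_\ell(\alpha) \, \beta.
\]
The only odd cohomology of $X$ is in degree three. Hence for degree reasons
\[
H * \alpha = q\, \Phi(\alpha), \qquad [\ell] * \alpha = q^2\, \Psi_\ell(\alpha).
\]
Substituting these and (\ref{eq-HH}) into $H * (H * \alpha) = (H * H) * \alpha$, we get the claim.
\end{proof}

\section{Two relations for the diagonal}
\label{sec-relations}

We write $H_1$, $H_2$ for the pull-backs of $H$ to $X \times X$.
Polynomials in $H_1$ and $H_2$ act as zero on $H^3(X, \Q)$, which has dimension $60$.

\subsection{The relation given by lines}

\begin{theorem}\label{thm-lines}
For a general quartic $X$ we have in $\CH_3(X \times X)$
\[
24 \cdot \Delta_X + \Phi = (3H_1 + H_2)(2H_1 + 2H_2)(H_1 + 3H_2).
\]
In particular, $\Phi$ acts on $H^3(X, \Q)$ as multiplication by $-24$.
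\end{theorem}
\begin{proof}
Let $f$ be the equation of $X$, and write
\[
f(sx + ty) = \sum_{i=0}^4 s^{4-i} t^i f_i(x,y).
\]
The forms $f_0$ and $f_4$ cut out $X \times X$ in $\P^4 \times \P^4$.
Let $Z \subset X \times X$ be the zero scheme of $f_1$, $f_2$, $f_3$.

Away from the diagonal, $Z$ is the preimage of $F$ under the smooth morphism which sends two distinct
points of $\P^4$ to the line through them. So there it is reduced, has dimension three, and agrees with $\Phi$.
Thus $Z$ has pure codimension three, and its cycle $a \Delta_X + \Phi$ represents the right-hand side of the relation.

To find $a$, let $x$ be the generic point of $X$. In affine coordinates centered at $x$ we have
$f = g_1 + g_2 + g_3 + g_4$, where $g_k$ is a form of degree $k$ in four variables. Then
\[
f(sx + ty) = \sum_{k=1}^4 (s+t)^{4-k} t^k g_k(y),
\]
so $f_1, \dots, f_4$ and $g_1, \dots, g_4$ span the same space of functions of $y$.
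No line on $X$ passes through $x$. Hence the $g_k$ have no common zero except the origin, and
they generate an ideal of colength $a = 1 \cdot 2 \cdot 3 \cdot 4$.
\end{proof}

\subsection{The relation given by conics meeting a line}

\begin{theorem}\label{thm-conics}
Let $X$ be a general quartic, and let $\ell \subset X$ be a line. Then in $\CH_3(X \times X)$ we have
\[
348 \cdot \Delta_X + \Psi_\ell = P(H_1, H_2) + Z_1 + Z_2,
\]
where $P$ is a cubic form with integer coefficients, $Z_1$ is supported on $\ell \times X$, and
$Z_2$ is supported on $X \times \ell$.
\end{theorem}
\begin{proof}
We fix $\ell \subset \P^4$ and vary the quartic. Let $V$ be the vector space of quartic forms vanishing on $\ell$,
let $U \subset V$ be the open set of general quartics, and let $\XX \to U$ be the universal family.
The surfaces $S$ form a smooth family over $U$. So Definition \ref{def-corr} gives a class
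$\Psi \in \CH^3(\XX \times_U \XX)$ which restricts to $\Psi_\ell$ on each fiber.

Consider the open set
\[
\Omega = \{ (x,y) \in \P^4 \times \P^4: \; x \ne y, \; x \notin \ell, \; y \notin \ell \}.
\]
If $(x,y) \in \Omega$, then $x$ and $y$ impose independent conditions on $V$.
Therefore the preimage of $\Omega$ in $\XX \times_U \XX$ is an open subset of a vector bundle over $\Omega$,
and its Chow ring is generated by $H_1$ and $H_2$ over $\Z$.
The complement of this preimage is the union of $\ell \times \XX$, $\XX \times \ell$ and the relative diagonal.
The last of these is irreducible of codimension three.
Applying the localization sequence to $\Psi$ and restricting to $X \times X$, we obtain
\[
\Psi_\ell = m \cdot \Delta_X + P(H_1, H_2) + Z_1 + Z_2
\]
with $m \in \Z$, and with $P$, $Z_1$, $Z_2$ as in the statement.

The action of $Z_1$ and $Z_2$ on $H^3(X, \Q)$ factors through the odd cohomology of $\ell \simeq \P^1$, and so is zero.
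Thus $\Psi_\ell$ acts as multiplication by $m$. By Proposition \ref{prop-quantum} and Theorem \ref{thm-lines},
\[
4m = 24^2 + 80 \cdot 24 - 3888 = -1392,
\]
and $m = -348$.
\end{proof}

\begin{corollary}\label{cor-upper}
For every smooth quartic threefold $X$, the class $12 \Delta_X$ decomposes.
\end{corollary}
\begin{proof}
By Lemma \ref{lemma-spec} we may assume that $X$ is general.
Restrict the two relations to the generic point of the first factor.
The classes $\Phi$, $\Psi_\ell$, $Z_1$ and the multiples of $H_1$ restrict to zero.
The class $H_2^3$ restricts to a zero-cycle defined over $\C$, and so does $Z_2$, since
$\CH_0(\ell_K)$ is generated by a complex point for $K = \C(X)$.
So (\ref{eq-generic}) holds for $N = 24$ and $N = 348$, and hence for $N = 348 - 14 \cdot 24 = 12$.
\end{proof}

\section{Degenerate quartics with torsion}
\label{sec-degen}

By a \emph{degenerate quartic} we mean a normal complete intersection of type $(2,4)$
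in the weighted projective space $\P(1,1,1,1,1,2)$, with coordinates $x_0, \dots, x_4, w$.
If the equation of degree two involves $w$, this is a quartic in $\P^4$. Otherwise it is
typically a double cover of a quadric.

\subsection{Contraction and smoothing}

A \emph{$(-1,-1)$-curve} on a smooth threefold is a smooth rational curve with normal bundle $\OO(-1)^{2}$.

\begin{proposition}\label{prop-surgery}
Let $W$ be a smooth projective threefold such that $|-K_W|$ has no base points, $(-K_W)^3 = 4$
and $H^2(W, T_W) = 0$. Let $C_1, \dots, C_r \subset W$ be disjoint $(-1,-1)$-curves.

Then there is a degenerate quartic $Y$ and a projective resolution $Y' \to Y$ with birationally ruled
exceptional divisors, such that the groups
\[
H^3(Y', \Z) \quad \text{and} \quad H_2(W, \Z) \big/ \langle [C_1], \dots, [C_r] \rangle
\]
have isomorphic torsion subgroups.
\end{proposition}
\begin{proof}
Let $\pi: W \to W_0$ be the contraction of the curves $C_i$ to ordinary double points of
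a compact complex space. We have $\pi_* T_W = T_{W_0}$ \cite[Section 3]{Fr}.
Furthermore $R^1\pi_* T_W = 0$ by the theorem on formal functions, because each of the bundles
$T_W|_{C_i} \otimes Sym^k N_{C_i}^*$ is a sum of line bundles of degree at least $-1$.
So the Leray spectral sequence gives $H^2(W_0, T_{W_0}) = 0$.

Since $W_0$ has isolated hypersurface singularities, it follows that
$\mathrm{Ext}^2(\Omega_{W_0}, \OO) = 0$, and that the map
\[
\mathrm{Ext}^1(\Omega_{W_0}, \OO) \to H^0(W_0, \mathcal{E}xt^1(\Omega_{W_0}, \OO))
\]
is surjective. Thus the Kuranishi space of $W_0$ is smooth and submerses onto the product of the deformation
spaces of the nodes (cf. \cite[Section 4]{Fr}). Let $M$ be a smooth fiber close to $W_0$.

\medskip

Topologically $M$ is obtained from $W$ by replacing a neighborhood $S^2 \times D^4$ of each $C_i$ with
$D^3 \times S^3$ \cite{Cl}. Removing the curves does not change $H_2$, as they have real codimension four.
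Gluing in $D^3 \times S^3$ attaches a three-cell along a sphere homologous to $C_i$, and then a six-cell.
Hence
\begin{equation}\label{eq-H2}
H_2(M, \Z) \simeq H_2(W, \Z) \big/ \langle [C_1], \dots, [C_r] \rangle.
\end{equation}

\medskip

We have $K_W = \pi^* K_{W_0}$ and $R\pi_* \OO_W = \OO_{W_0}$. So $|-K_{W_0}|$ has no base points, and
$H^1(W_0, -K_{W_0}) = 0$ by the Kawamata--Viehweg vanishing theorem on $W$.
Therefore anticanonical sections extend to nearby fibers, $|-K_M|$ has no base points, and $(-K_M)^3 = 4$.

Let $\phi: M \to Y$ be the first map in the Stein factorization of the anticanonical morphism.
It is bimeromorphic, $Y$ is normal and projective, and $-K_M = \phi^* \OO_Y(1)$ for an ample globally generated
line bundle $\OO_Y(1)$. It follows that $\omega_Y = \OO_Y(-1)$, that $\phi$ is crepant, and that
$Y$ has Gorenstein canonical singularities.

By vanishing and Serre duality, $H^i(Y, \OO_Y(k)) = 0$ for $i = 1, 2$ and all $k$.
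Let $s_1, s_2$ be general sections of $\OO_Y(1)$. They cut out a smooth connected curve with canonical bundle
$\OO(1)$ of degree four, so of genus three.
They form a regular sequence in the ring $R = \bigoplus_k H^0(Y, \OO_Y(k))$, and
$R/(s_1, s_2)$ is the canonical ring of this curve.
The canonical ring of a curve of genus three, hyperelliptic or not, is a complete intersection with
generators of degrees $1,1,1,2$ and relations of degrees $2, 4$.
Lifting these to $R$, we see that $Y$ is a degenerate quartic.

\medskip

By Moishezon's theorem \cite{Mo}, a sequence of blow-ups with smooth centers turns $M$ into a projective manifold $Y'$.
The exceptional divisors of these blow-ups are ruled. The other exceptional divisors of $Y' \to Y$
are crepant divisors over a threefold with canonical singularities, and such divisors are
birationally ruled \cite[Corollary 2.14]{Re} (see also \cite{Kaw}).
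Finally, blow-ups do not change the torsion in $H^3$, and the torsion subgroups of
$H^3(M, \Z)$ and $H_2(M, \Z)$ are isomorphic. We conclude by (\ref{eq-H2}).
\end{proof}

\subsection{Five points and two lines}

Fix points $p_1, \dots, p_5 \in \P^3$, no four of them coplanar.
The twisted cubics through these points form a two-dimensional family which covers a dense subset of $\P^3$.

Let $\Gamma$ be such a cubic, and let $L$ be the chord through two other points of $\Gamma$.
Then $\Gamma \cup L$ is the complete intersection of two quadrics.
A quadric containing $L$ and all the $p_i$ meets $\Gamma$ in seven points, and so contains $\Gamma$.
Thus these quadrics form a pencil with base scheme $\Gamma \cup L$.
In particular $L$ determines $\Gamma$. The pairs $(\Gamma, L)$ depend on four parameters,
so a general line in $\P^3$ arises in this way.

Now let $L_1$, $L_2$ be two general lines, and let $\Gamma_1$, $\Gamma_2$ be the corresponding cubics. Let
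\[
\sigma: W \to \P^3
\]
be the blow-up of $p_1, \dots, p_5, L_1, L_2$. We denote the exceptional divisors by
$E_1, \dots, E_5, G_1, G_2$, and the pull-back of the hyperplane class by $h$. Then
\[
-K_W = A_1 + A_2, \qquad A_j = 2h - E_1 - \dots - E_5 - G_j.
\]
The linear system $|A_j|$ is a pencil. Its base scheme is the proper transform $c_j$ of $\Gamma_j$,
and
\begin{equation}\label{eq-cj}
A_j \cdot c_j = 6 - 5 - 2 = -1, \qquad -K_W \cdot c_j = 12 - 10 - 2 = 0.
\end{equation}

\begin{lemma}\label{lemma-W}
The threefold $W$ satisfies the assumptions of Proposition \ref{prop-surgery}.
\end{lemma}
\begin{proof}
Blowing up a point lowers the anticanonical degree by $8$, and blowing up a line lowers it by $10$.
So $(-K_W)^3 = 64 - 40 - 20 = 4$.

The cokernel of $T_W \to \sigma^* T_{\P^3}$ has the same cohomology as the normal bundle of the center of $\sigma$.
As $H^1(L_j, \OO(1)^2) = 0$ and $H^2(\P^3, T_{\P^3}) = 0$, we get $H^2(W, T_W) = 0$.

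The base locus of $|-K_W| = |A_1 + A_2|$ is contained in $c_1 \cup c_2$.
By (\ref{eq-cj}), a section of $-K_W$ which does not vanish identically on $c_j$ has no zeros on $c_j$.
By symmetry it is enough to find such a section for $c_1$.
Anticanonical sections are quartics which contain the two lines and are singular at the five points, so
\[
h^0(-K_W) \ge 35 - 2 \cdot 5 - 5 \cdot 4 = 5.
\]
On the other hand $c_1$ is the complete intersection of two members of $|A_1|$, which gives
the Koszul sequence
\[
0 \to \OO_W(G_1 - G_2) \to \OO_W(A_2)^{2} \to I_{c_1}(-K_W) \to 0.
\]
We have $H^1(\OO_W(G_1 - G_2)) = H^1(\P^3, I_{L_2}) = 0$ and $h^0(A_2) = 2$.
Hence $h^0(I_{c_1}(-K_W)) \le 4$, and the required section exists.
\end{proof}

\subsection{Two configurations of curves}

Intersection numbers with $h$, $E_i$, $G_j$ identify $H_2(W, \Z)$ with
$\Z \oplus \Z^5 \oplus \Z^2$. Let $e_1, \dots, e_5$ be the standard basis of $\Z^5$.
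We will use the proper transforms of the following curves:
\[
\begin{array}{c|l|l}
 & \text{curve in } \P^3 & \text{class} \\ \hline
l_{ij} & \text{the line through } p_i, p_j & (1; \, e_i + e_j; \, 0,0) \\
t & \text{the line through } p_1 \text{ meeting } L_1, L_2 & (1; \, e_1; \, 1,1) \\
q_k & \text{the conic through } p_2, p_3, p_k \text{ meeting } L_1, L_2 & (2; \, e_2 + e_3 + e_k; \, 1,1) \\
c_1 & \Gamma_1 & (3; \, e_1 + \dots + e_5; \, 2,0) \\
c_2 & \Gamma_2 & (3; \, e_1 + \dots + e_5; \, 0,2)
\end{array}
\]
Here $k = 4, 5$. We write $\Pi_k$ for the proper transform of the plane $\langle p_2, p_3, p_k \rangle$,
and $\Lambda_j$ for that of the plane $\langle p_1, L_j \rangle$. Their classes are
\[
\Pi_k = h - E_2 - E_3 - E_k, \qquad \Lambda_j = h - E_1 - G_j.
\]

\begin{lemma}\label{lemma-normal}
All the curves in the table are $(-1,-1)$-curves.
\end{lemma}
\begin{proof}
The normal bundle of $l_{ij}$ is $\OO(1)^2 \otimes \OO(-p_i - p_j)$.
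The normal bundle of $c_j$ is $\OO(A_j)^2|_{c_j}$, and we use (\ref{eq-cj}).

The surface $\Lambda_1$ is a plane blown up at $p_1$ and at its intersection with $L_2$,
and $t$ comes from the line through these two points.
The surface $\Pi_k$ is a plane blown up at five general points, and $q_k$ comes from the conic through them.
So $t \subset \Lambda_1$ and $q_k \subset \Pi_k$ have self-intersection $-1$.
As $\Lambda_1 \cdot t = \Pi_k \cdot q_k = -1$, both normal bundles are extensions of $\OO(-1)$ by $\OO(-1)$,
and such extensions split.
\end{proof}

\begin{lemma}\label{lemma-disjoint}
Each of the sets
\[
\Sigma_3 = \{ l_{12}, \, l_{13}, \, t, \, l_{45}, \, q_4, \, q_5 \}, \qquad
\Sigma_4 = \{ l_{12}, \, l_{13}, \, l_{14}, \, l_{15}, \, t, \, c_1, \, c_2 \}
\]
consists of pairwise disjoint curves.
\end{lemma}
\begin{proof}
Distinct lines through $p_1$ become disjoint in $W$. The line $l_{45}$ misses $l_{12}$ and $l_{13}$ because
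no four of the points are coplanar, and it misses $t$, which comes from a general line through $p_1$.

The points where $t$, $L_1$ and $L_2$ meet the plane $\langle p_2, p_3, p_k \rangle$ are three general points
of this plane. Indeed, one can choose $t$ first, and then draw each $L_j$ from an arbitrary point of the plane to a point of $t$.
Hence $t$ misses $q_k$.

For the remaining pairs we use the following remark: if a surface contains $C$, does not contain an irreducible curve $C'$,
and has intersection number zero with $C'$, then $C$ and $C'$ are disjoint. It applies as follows:
\[
\begin{array}{c|c|l}
C & C' & \text{surface} \\ \hline
q_k & l_{12}, \; l_{13}, \; l_{45} & \Pi_k \\
q_4 & q_5 & \Pi_4 \\
t & c_j & \Lambda_j \\
l_{1i} & c_j & \text{a plane through } p_1, p_i \text{ and a third of the five points} \\
c_1 & c_2 & \text{the quadric cone over } \Gamma_1 \text{ with vertex } p_1
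\end{array}
\]
The proper transform of the cone has class $2h - 2E_1 - E_2 - \dots - E_5$.
It does not contain $c_2$, because $\Gamma_2$ is general and is chosen independently of $\Gamma_1$.
\end{proof}

\begin{lemma}\label{lemma-lattice}
For $N = 3, 4$, the class $\gamma = (1; \, 2e_1; \, 0,0)$ has order $N$ in
$H_2(W, \Z) / \langle \Sigma_N \rangle$.
\end{lemma}
\begin{proof}
From the table of classes we read off
\begin{equation}\label{eq-gamma}
\begin{aligned}
3 \gamma &= 2(l_{12} + l_{13} + t) + l_{45} - q_4 - q_5, \\
4 \gamma &= 2(l_{12} + l_{13} + l_{14} + l_{15} + t) - c_1 - c_2.
\end{aligned}
\end{equation}
Suppose that a linear combination of the curves in $\Sigma_N$ has degree zero on
$E_2, \dots, E_5, G_1, G_2$.
For $N = 3$, the divisors $E_4$ and $E_5$ show that the coefficients of $q_4$, $q_5$, $l_{45}$ are $-u$, $-u$, $u$ for some $u$.
For $N = 4$, the divisors $G_1$ and $G_2$ show that the coefficients of $c_1$, $c_2$, $t$ are $-u$, $-u$, $2u$.
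In both cases the other divisors force each remaining coefficient to be $2u$.
So the combination is $u$ times the right-hand side of (\ref{eq-gamma}), and it is integral exactly when $u \in \Z$.
Thus $\Z\gamma \cap \langle \Sigma_N \rangle = N\Z\gamma$.
\end{proof}

\begin{corollary}\label{cor-lower}
For $N = 3$ and $N = 4$ there is a degenerate quartic $Y_N$ such that $m\Delta_{Y_N}$ decomposes only if $N$ divides $m$.
\end{corollary}
\begin{proof}
By Lemmas \ref{lemma-W}, \ref{lemma-normal} and \ref{lemma-disjoint}, Proposition \ref{prop-surgery} applies to $W$ and $\Sigma_N$.
By Lemma \ref{lemma-lattice} it gives a resolution with an element of order $N$ in $H^3$.
Now use Proposition \ref{prop-brauer}.
\end{proof}

\section{Very general quartic threefolds}
\label{sec-main}

We call a quartic \emph{very general} if the coefficients of its equation are algebraically independent over $\Q$.
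This excludes a countable union of hypersurfaces in the space of quartic forms.
Any two very general quartics are conjugate under an automorphism of the field $\C$, so they have the same torsion order.

\begin{theorem}\label{thm-main}
1) The torsion order of every smooth complex quartic threefold divides $12$.

2) The torsion order of a very general complex quartic threefold is equal to $12$.
\end{theorem}
\begin{proof}
1) This is Corollary \ref{cor-upper}.

2) Let $m$ be the torsion order of a very general quartic.
Let $Y = \{ g_2 = g_4 = 0 \}$ be one of the threefolds $Y_3$, $Y_4$ of Corollary \ref{cor-lower}.
Choose a quartic form $f(x_0, \dots, x_4)$ whose coefficients are algebraically independent over the field
generated by those of $g_2$ and $g_4$. Consider the family
\[
g_2 + s \cdot w = g_4 + s \cdot f = 0
\]
in $\P(1,1,1,1,1,2)$. For all but countably many $s \in \C$, eliminating $w$ identifies the fiber
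with a very general quartic. Over a Zariski neighborhood of $s = 0$ the fibers are integral complete intersections,
and the family is flat. By Lemma \ref{lemma-spec}, $m\Delta_Y$ decomposes.
Hence $m$ is divisible by $3$ and by $4$, and 1) gives $m = 12$.
\end{proof}

\begin{corollary}
Let $X$ be a very general quartic threefold.

1) Every dominant rational map $\P^{3+k} \dashrightarrow X \times \P^k$, $k \ge 0$, has degree divisible by $12$.

2) Let $W$ be a conic bundle over a rational variety, or a smooth cubic hypersurface, of dimension $3 + k$.
Then every dominant rational map $W \dashrightarrow X \times \P^k$ has degree divisible by $6$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm-main}, $\Tor(X \times \P^k) = 12$.
Resolve the indeterminacy of the map and apply (\ref{eq-degree}).
In 2) we also use Example \ref{ex-conic}; projection from a line makes a smooth cubic birational to a conic bundle
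over a projective space.
\end{proof}

\end{document}
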